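\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Rf}{\mathsf{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\area}{\operatorname{area}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Free boundary minimal surfaces of Costa--Hoffman--Meeks type]{Free Boundary Minimal Surfaces of Costa--Hoffman--Meeks Type in the Unit Three-Ball in Every Genus at Least Two}
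\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $g\ge2$ we construct two noncongruent embedded free boundary minimal surfaces in the unit 3-ball with genus $g$, three boundary components, and the symmetries of the Costa--Hoffman--Meeks surface of genus $g$. As $g\to\infty$ those of smaller area converge to the union of the critical catenoid and the equatorial disk. Theorems of Kapouleas--Li and of Carlotto--Schulz--Wiygul gave such surfaces only when the genus exceeds an unspecified constant. Our surfaces arise from a mountain pass point and a local maximum of a function of two conformal parameters.
\end{abstract}

\maketitle

\section{Introduction}

The Costa--Hoffman--Meeks surfaces \cite{HM} are complete embedded minimal surfaces in $\R^3$ with three ends. The one of genus $g$ contains $g+1$ horizontal lines and is invariant under the antiprismatic group, a dihedral group of order $4g+4$. For large $g$ it resembles a catenoid crossed by the plane of its waist.

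A minimal surface in the unit ball $\B^3$ is said to have free boundary if it meets $\Sph^2=\partial\B^3$ orthogonally along its boundary. The roles of the plane and the catenoid are played here by the equatorial disk $\D$ and the critical catenoid $\K$. The work of Fraser and Schoen \cite{FS11,FS16} on the Steklov problem has led to many further examples. Carlotto, Franz and Schulz \cite{CFS} found surfaces with connected boundary and any genus. Karpukhin, Kusner, McGrath and Stern \cite{KKMS} realized every orientable topological type by a surface of area less than $2\pi$.

The analogues of the Costa--Hoffman--Meeks surfaces, however, have been available only in high genus. Kapouleas and Li \cite[Theorem 1.1]{KL} obtained them for all sufficiently large $g$ by desingularizing $\K\cup\D$. Ketover \cite{Ket} gave a min-max construction for each $g\ge1$. His surfaces have genus $g$ and at most three boundary components, but they are known to have exactly three only for large $g$; see \cite[Section 2]{FrS} and \cite[Appendix D]{CSW}. Carlotto, Schulz and Wiygul \cite[Theorem 1.1]{CSW} then found, again for large $g$, a second surface with the same topology and symmetry group. None of these arguments gives an explicit genus.

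\medskip
\textbf{Question}: \textit{For which $g$ does $\B^3$ contain an embedded free boundary minimal surface of genus $g$ with three boundary components and antiprismatic symmetry of order $4g+4$?}
\medskip

We answer this for every $g\ge2$.

\begin{theorem}\label{T:main}
For every integer $g\ge2$ there are two smooth, compact, connected, orientable, embedded free boundary minimal surfaces $\Sigma_g,\Sigma_g'\subset\B^3$ with the following properties.\\
(i). Each has genus $g$ and three boundary components.\\
(ii). Each meets $\D$ exactly along $g+1$ diameters, and its full symmetry group is the antiprismatic group of order $4g+4$.\\
(iii). $\area(\Sigma_g)<\area(\Sigma'_g)$ and $\area(\Sigma_g)<\area(\K)+\pi-\frac{\pi}{2g+2}$.\\
(iv). As $g\to\infty$, $\Sigma_g$ tends to $\K\cup\D$ in the Hausdorff sense, and smoothly away from the circle $\K\cap\D$. Moreover $\area(\Sigma_g)\to\area(\K)+\pi$.
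\end{theorem}

We do not decide the case $g=1$. We also prove no uniqueness statement, and so we do not claim that for large $g$ our surfaces coincide with those of \cite{KL,Ket,CSW}.

The method goes back to Douglas and Courant \cite{Cou}: one minimizes the Dirichlet energy in each conformal class and then varies the class. In the ball this is closely related to the eigenvalue optimization of \cite{FS16,KKMS}. The energy as a function of both map and conformal class has recently been used in \cite{KS} for index computations and in \cite{PSW} for a computer assisted construction in genus zero. Our symmetries leave two conformal parameters. In each class the minimizer is essentially unique, because its components are lowest Steklov eigenfunctions of their symmetry types (compare \cite{KM}). The minimal energy is therefore a $C^1$ function $F$ on a quadrant.

The core of the proof is to find a point of the quadrant, and a separating curve on which $F$ is smaller than at that point. This yields a mountain pass point and a local maximum, in agreement with the equivariant index information in \cite{CSW}. For $g=2$ the two bounds differ by less than one percent, and we obtain them from explicit solutions of the linear problems involved. All numerical inequalities below are evaluations of elementary functions.

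\subsection*{Organization of the presentation}
In section \ref{S:red} we define $F$ and show that its critical points give conformal maps. In section \ref{S:emb} we prove that these maps are embeddings. Section \ref{S:ends} describes $F$ near the ends of the quadrant. Sections \ref{S:up} and \ref{S:low} contain the upper and the lower bound. In section \ref{S:main} we find the critical points and prove \ref{T:main}.

\subsection*{Notations and conventions}
Throughout, $m=g+1\ge3$ and $\alpha=1/m$. Points of $\R^3=\C\times\R$ are written $(w,z)$. We set
\[
V_0=\R\times\R,\quad V_1=e^{i\pi\alpha}\R\times\R,\quad V_L=e^{i\pi\alpha/2}\R\times\{0\},\quad
\Wc=\{0\le\arg w\le\pi\alpha,\ z\ge0\},
\]
where the cone $\Wc$ is closed. Let $\Rf_0,\Rf_1,\Rf_L$ be the reflections through $V_0,V_1,V_L$. They generate the antiprismatic group $\G_m$, of order $4m$. Outward conormals are denoted by $\eta$. Recall \cite{FS11,KL} that $\area(\K)=2\pi/s_\infty$, where $s_\infty=1.1996\ldots$ is the positive root of $s=\coth s$. Auxiliary letters introduced within a proof are local to it.

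\section{Equivariant harmonic maps and the reduced energy}\label{S:red}

\subsection*{The model surfaces}

\begin{definition}\label{D:M}
For $(A,B)\in\Qc:=(0,\infty)^2$ let $P=[-B,A]\times[0,\pi]$, with coordinates $(t,\theta)$ and marked point $o=(0,\pi)$. We divide $\partial P$ into five sides, in cyclic order
\[
T=\{t=-B\},\quad S_1=[-B,0]\times\{\pi\},\quad L=[0,A]\times\{\pi\},\quad E=\{t=A\},\quad S_0=\{\theta=0\}.
\]
Let $M$ be obtained from $\G_m\times P$ by identifying $(\gamma,p)$ with $(\gamma\Rf_0,p)$, $(\gamma\Rf_1,p)$, $(\gamma\Rf_L,p)$ for $p$ in $S_0$, $S_1$, $L$ respectively.
\end{definition}

$M$ is a connected surface on which $\G_m$ acts. It is orientable because each generator reverses the orientation of $\C$. The pair $\Rf_0,\Rf_1$ generates a subgroup of index two, while each of the other two pairs generates $\G_m$. Hence the copies of $T$ form two boundary circles, the copies of $E$ form one, and the copies of $o$ form a single point. The flat metric has geodesic boundary and cone angle $4\pi m$ at $o$. It makes $M$ a Riemann surface of Euler characteristic $1-2m$, so $M$ has genus $m-1$ and three boundary components.

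\begin{definition}\label{D:F}
Let $\Hc=\Hc^w\oplus\Hc^z$ be the space of $u=(w,z)\in H^1(P;\R^3)$ which map $S_0,S_1,L$ into $V_0,V_1,V_L$ respectively. We identify these with the $\G_m$-equivariant $H^1$ maps on $M$. With $\En(u)=\frac1\pi\int_P|\nabla u|^2$ we define the reduced energy
\[
F(A,B)=2m\,\inf\{\En(u): u\in\Hc,\ |u|=1\text{ on }T\cup E\}.
\]
We define $F^0\ge F$ in the same way, with the additional constraint $z\equiv0$.
\end{definition}

A conformal $u\in\Hc$ has area $2\pi m\,\En(u)$ on $M$. We write $\En(u;X)$ for the energy on $X\subset P$, and $\av{f}_t=\frac1\pi\int_0^\pi f(t,\theta)\,d\theta$.

We expand elements of $\Hc$, with real coefficients, in the following orthonormal \emph{modes}:
\begin{equation}\label{E:modes}
\begin{array}{lll}
t\le0:& (e^{i(j+\alpha)\theta},0),\ j\in\Z;& (0,1)\text{ and }(0,\sqrt2\cos j\theta),\ j\ge1;\\[2pt]
t\ge0:& (e^{i(j+\alpha/2)\theta},0),\ j\in\Z;& (0,\sqrt2\cos(j+\tfrac12)\theta),\ j\ge0.
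\end{array}
\end{equation}
A mode of frequency $\mu\ge0$ with coefficient $c(t)$ contributes $\int(c'^2+\mu^2c^2)\,dt$ to $\En$. On $t\le0$ we call the two modes of frequencies $\alpha$ and $0$ \emph{low}. The others, which have $\mu\ge1-\alpha$, are \emph{high}. On $t\ge0$ all frequencies are at least $\alpha/2$, and so for $0\le t_1<t_2$
\begin{equation}\label{E:cyl}
2m\,\En(u;\{t_1<t<t_2\})\ge\big(\av{|u|^2}_{t_1}+\av{|u|^2}_{t_2}\big)\tanh\tfrac{\alpha(t_2-t_1)}4 .
\end{equation}
Equality holds only for multiples of $\big(\cosh\frac{\alpha(2t-t_1-t_2)}4\,e^{i\alpha\theta/2},0\big)$.

\subsection*{The minimizers}

\begin{prop}\label{P:min}
For each $(A,B)\in\Qc$ there is exactly one minimizer $u=(w,z)$ for $F$ with values in $\Wc$. It satisfies the following.\\
(i). $u$ is smooth and harmonic on $M$, $|u|<1$ off $\partial M$, and $\partial_\eta u=\rho u$ on $\partial M$ with $\rho>0$.\\
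(ii). On $P$, $w$ vanishes only at $o$, and $0<\arg w<\pi\alpha$ off $S_0\cup S_1$. Also $w_\theta\ne0$ at interior points of $S_0$ and $S_1$. If $z\not\equiv0$, then $z>0$ on $P\setminus L$ and $z_\theta\ne0$ at interior points of $L$.\\
(iii). The form $q(v)=\int_P|\nabla v|^2-\int_{T\cup E}\rho|v|^2$ is nonnegative on $\Hc$. Its kernel in $\Hc^w$ is $\R w$. If $z\not\equiv0$, its kernel in $\Hc^z$ is $\R z$.\\
The same holds for $F^0$, with $\Hc$ replaced by $\Hc^w$.
\end{prop}

\begin{proof}
Let $f$ be the $\pi$-periodic function which is the identity on $[0,\pi\alpha]$ and decreases linearly to $0$ on $[\pi\alpha,\pi]$. The map $\Pi(w,z)=(|w|e^{if(\arg w)},|z|)$ is 1-Lipschitz, preserves the norm, takes values in $\Wc$, and maps each of $V_0,V_1,V_L$ into itself. The direct method followed by $\Pi$ thus gives a minimizer with values in $\Wc$.

Averaging variations over $\G_m$ shows that $u$ is weakly harmonic on $M$ with free boundary on $\Sph^2$. On a surface such maps are smooth up to the boundary \cite{Sch,LP}. Since $|u|^2$ is subharmonic and $u(o)=0$, the Hopf lemma gives (i).

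At the corner $E\cap L$ we have $|w|=1$, so $w\not\equiv0$. As $\G_m$ acts irreducibly on $\C$, no nonzero linear function of $w$ vanishes on an open set. Now $\Im w$ and $\Im(\bar we^{i\pi\alpha})$ are nonnegative on $P\cup\Rf_LP$, $\Re w$ on $P\cup\Rf_0P$, $\Re(we^{-i\pi\alpha})$ on $P\cup\Rf_1P$, and $z$ on $P\cup\Rf_0P\cup\Rf_1P$. The strong maximum principle and the Hopf lemma give (ii). On $\partial M$ we use here that a zero of one of these functions is also a zero of its normal derivative.

Let $v\ne0$ minimize $\int|\nabla v|^2/\int\rho|v|^2$ on $\Hc^w$. Then $\Pi v$ does too, so it is an eigenfunction, and the argument for (ii) applies to it. Since $\pi\alpha<\pi/2$, it is not orthogonal to $w$. Hence the minimum is $1$. Moreover every such $v$ is real on $S_0$ with $|v|=|\Pi v|>0$ there, so the eigenspace is one-dimensional. The same argument applies to $\Hc^z$ if $z\not\equiv0$.

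For any competitor $v$ in \ref{D:F} we have
\[
0\le\pi\big(\En(v)-\En(u)\big)=q(v)=q(v-u).
\]
If $z\equiv0$, take $v=(w,\epsilon\zeta)/\sqrt{1+\epsilon^2\zeta^2}$ with $\zeta\in\Hc^z$ Lipschitz. Letting $\epsilon\to0$ gives $q(\zeta)\ge0$. This proves (iii).

A second minimizer $v$ with values in $\Wc$ has $q(v)=0$. So $v=(cw,\zeta)$, and $c=1$ by evaluation at $E\cap L$. Then $\zeta=z$ on $\partial M$, and hence on $M$.
\end{proof}

From now on ``the minimizer'' means the one in \ref{P:min}.

\begin{prop}\label{P:crit}
$F$ and $F^0$ are $C^1$, and in terms of the minimizer
\begin{equation}\label{E:dF}
2m\av{|u_\theta|^2-|u_t|^2}_t=\begin{cases}\partial_AF&\text{for }0<t\le A,\\ \partial_BF&\text{for }-B\le t<0,\end{cases}
\end{equation}
and likewise for $F^0$. Moreover:\\
(i). At every point of $\Qc$, at least one of $\partial_AF^0$ and $\partial_BF^0$ is positive.\\
(ii). At a critical point of $F$ the minimizer is weakly conformal and $z\not\equiv0$.
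\end{prop}

\begin{proof}
Identify the rectangles $P$ by stretching $\{t\le0\}$ and $\{t\ge0\}$ linearly. Then $\En$ becomes a coercive quadratic form on a fixed space, depending smoothly on $(A,B)$. By uniqueness the minimizer depends continuously on $(A,B)$ in $H^1$. Using the minimizers at two nearby points as competitors for each other, we see that $F$ is $C^1$, and that its derivatives are those of $2m\En$ with $u$ held fixed. These are the averages of the left side of \ref{E:dF} over $0<t<A$ and over $-B<t<0$.

The Hopf function $\Omega=|u_t|^2-|u_\theta|^2-2i\,u_t\cdot u_\theta$ is holomorphic in $t+i\theta$ and real on $\partial P\setminus\{o\}$. So $\av{\Re\Omega}_t$ is constant on each of the two intervals, which gives \ref{E:dF}.

Since $u$ is smooth on $M$, $\Omega$ has at most a simple pole at $o$. Let $\Theta$ map $P$ conformally onto the upper half-plane, with $\Theta(o)=\infty$. By reflection and Liouville's theorem, $\Omega=c_0+c_1\Theta$ with $c_0,c_1\in\R$. Thus $\Omega$ is constant or strictly monotone along $\partial P\setminus\{o\}$.

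If $z\equiv0$, then $w$ is real on $S_0$ and equals $1$ at both ends. So $w_t=0$, and hence $\Omega<0$, at an interior point of $S_0$. By monotonicity $\Omega<0$ on all of $T$ or on all of $E$. This proves (i), and shows that $z\not\equiv0$ at a critical point of $F$. At such a point $\Omega$ has a zero on $T$ and a zero on $E$, so $\Omega\equiv0$.
\end{proof}

\section{Embeddedness}\label{S:emb}

We show that $u(P)$ is a radial graph. The argument is of Rad\'o type, as is the one for genus zero in \cite[Proposition 8.1]{FS16}.

Fix a critical point of $F$, with minimizer $u$. The radial projection $\bar u=u/|u|$ maps $P\setminus\{o\}$ into the convex spherical triangle $\Delta=\Wc\cap\Sph^2$. Below, $\ell$ denotes a nonzero linear function of $u$. By equivariance $u(M)$ spans $\R^3$, so $\ell$ and $\partial_\eta\ell$ cannot both vanish on an arc. A \emph{nodal domain} is a component $N$ of $\{\ell\ne0\}$ in the closed rectangle $P$. With $\ell_N=|\ell|1_N$ and $S=S_0\cup S_1\cup L$ we have
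\begin{equation}\label{E:nodal}
q(\ell_N)=\int_{S\cap N}\ell\,\partial_\eta\ell .
\end{equation}
We use repeatedly that two paths in $P$ joining interlaced pairs of boundary points must meet.

\begin{lemma}\label{L:mono}
(i). Every nodal domain meets $S$.\\
(ii). On $S_0$ and on $S_1\setminus\{o\}$, $z/|w|$ increases strictly towards $T$.\\
(iii). $\bar u$ is injective on $T$ and on $E$.
\end{lemma}

\begin{proof}
(i). Otherwise $\ell_N\in\Hc^z$ and $q(\ell_N)=0$. Then $\ell_N$ is a nonzero multiple of $z$, although it vanishes on $S_0$.

(ii). Let $\ell=z-\lambda\Re w$ with $\lambda>0$. Then $\ell<0$ on $L\setminus\{o\}$ and $\partial_\eta\ell=0$ on $S_0$. On $S_1$ we have $w_\theta\in ie^{i\pi\alpha}[0,\infty)$, so $\partial_\eta\ell\ge0$ there.

A negative nodal domain missing $L$ would give $\ell_N\in\Hc^z$ with $q(\ell_N)\le0$. Then $\ell$ would be a multiple of $z$, which is false. A positive nodal domain missing $S_1$ would give a real-valued $\ell_N\in\Hc^w$ with $q(\ell_N)=0$, although $w$ is not real-valued. So negative domains meet $L$ and positive domains meet $S_1$.

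Suppose that $p,p'\in S_0$, that $p$ is nearer to $T$, and that $\ell(p)<0<\ell(p')$. A negative path from $p$ to $L$ would meet a positive path from $p'$ to $S_1$. Hence $z/|w|$ is monotone on $S_0$, and strictly so because $\ell$ cannot vanish on a subarc. For $S_1$ use $\ell=z-\lambda\Re(we^{-i\pi\alpha})$ and $e^{i\pi\alpha}\ell_N\in\Hc^w$, and exchange the roles of $S_0$ and $S_1$.

(iii). Let $\ell=\Im(we^{-i\phi})$ with $0<\phi<\pi\alpha$. It is negative on $S_0$, positive on $S_1\setminus\{o\}$, and does not change sign on $L$. By (i) and interlacing, no positive point precedes a negative point as we move along $T$ from $S_0$ to $S_1$. So $\arg w$ is monotone on $T$, and strictly so as before.

Next let $y=\Im(we^{-i\pi\alpha/2})$ and $\ell=y-\lambda z$ with $\lambda\in\R$, so that $\ell=0$ on $L$. By (ii), $y/z$ increases as we traverse first $S_0$ from $E$ to $T$ and then $S_1$ from $T$ to $o$. By (i) and interlacing, no positive point of $\ell$ precedes a negative point as we move along $E$ from $S_0$ to $L$. So $y/z$ is strictly monotone on $E\setminus L$. The remaining point of $E$ is the only one where $z=0$.
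\end{proof}

\begin{prop}\label{P:emb}
At a critical point $(A,B)$ of $F$, the minimizer embeds $M$ as a free boundary minimal surface of area $\pi F(A,B)$ which satisfies \ref{T:main}.i and \ref{T:main}.ii.
\end{prop}

\begin{proof}
\textit{Step 1: $u$ is an immersion.}
Suppose that $d\bar u$ is singular at an interior point $p$ of $P$. Then some $\ell$ vanishes at $p$ together with its gradient, so there are four consecutive sectors at $p$ on which $\ell$ has alternating signs. By the maximum principle they lie in different nodal domains. By \ref{L:mono}.i, $\ell$ then alternates in sign at four cyclically ordered points of $S$. But by \ref{L:mono}.ii, $\bar u$ maps $S\setminus\{o\}$ into $\partial\Delta$ and weakly preserves the cyclic order. This contradicts the convexity of $\Delta$.

On $\partial P\setminus\{o\}$ we have $du\ne0$ by \ref{P:min}.i and ii. In a conformal coordinate at $o$, the set $P\cup\Rf_LP$ is a sector of angle $\pi/m$ on which $\Im w\ge0$. So the order of vanishing $k$ of $w$ at $o$ is at most $m$. Equivariance under $\Rf_1\Rf_L$ gives $k\equiv\pm1\pmod{2m}$, and so $k=1$. Since $u$ is conformal, it is an immersion. Also $dz(o)=0$, because $z$ vanishes on the $2m$ copies of $L$.

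\textit{Step 2: $\bar u$ is injective in the interior of $P$.}
Remove a small half-disk about $o$. Its semicircle is mapped by $\bar u$ close to the equatorial side of $\Delta$. In the limit the boundary curve is $\partial\Delta$, traversed once, with two subarcs replaced by the simple arcs $\bar u(T)$ and $\bar u(E)$. These arcs cut off Jordan domains $\Delta_T,\Delta_E\subset\Delta$. The winding number of the curve is therefore $\pm(1-1_{\Delta_T}-1_{\Delta_E})$, which has absolute value at most one. The Jacobian of $\bar u$ has constant sign, so almost every point of $\Delta$ has at most one preimage. Since $\bar u$ is open, it is injective.

\textit{Step 3: $u$ is injective.}
By \ref{P:min}.ii, $u$ maps the interior of $P$ into the interior of $\Wc$. It maps $S_0$ and $S_1\setminus\{o\}$ into the open vertical faces of $\Wc$, injectively by \ref{L:mono}.ii. It maps $L$ onto a radius of $\D$, injectively by Step 1. As $\Wc$ is a fundamental domain of $\G_m$, $u$ is injective on $M\setminus\partial M$.

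Suppose that two sheets meet at a point of $\Sph^2$. If they are transverse, they intersect along a curve orthogonal to $\Sph^2$. If they are tangent, they are graphs over a half-disk in spherical coordinates. The difference of the two functions solves a linear elliptic equation and has zero normal derivative, so by the Hopf lemma it has interior zeros. Both cases contradict interior injectivity.

\textit{Step 4: the symmetries.}
By \ref{P:min}.ii, $u(M)\cap\D$ consists of $m$ diameters. A symmetry of $u(M)$ preserves the horizontal tangent plane at the origin, and hence these diameters. The isometries with this property form a group of order $8m$, generated by $\G_m$ and $z\mapsto-z$. The last map is not a symmetry, because near the origin $u(M)$ is a nonflat graph over $\D$.
\end{proof}

\section{The reduced energy near the ends of the quadrant}\label{S:ends}

For the minimizer we write $z_0(t)=\av{z}_t$ and $b=\alpha B$.

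\begin{lemma}\label{L:flux}
If $b\ge3$ and $\partial_BF\ge0$, then $|z_0(-B)-z_0(0)|\le b/\cosh(b/2)$.
\end{lemma}

\begin{proof}
A coefficient of frequency $\mu$ satisfies $c(-\frac B2)=\frac{c(0)+c(-B)}{2\cosh(\mu B/2)}$. The function $\mu/\cosh(\mu B/2)$ decreases for $\mu\ge\alpha$, and $|u|\le1$. So at $t=-B/2$, \ref{E:dF} gives
\[
z_0'^2\le\av{|u_t|^2}\le\av{|u_\theta|^2}\le\alpha^2/\cosh^2(b/2).
\]
The claim follows because $z_0$ is linear on $[-B,0]$.
\end{proof}

\begin{lemma}\label{L:ends}
Fix $m\ge3$, a compact interval $I\subset(0,\infty)$, and $U<3$.\\
(i). $\limsup_{A\to0}\,\sup_BF(A,B)\le1$.\\
(ii). $\inf_{A\ge\log3}F(A,3m/2)>1$.\\
(iii). Given $A_0>0$, for all large $B$ we have $\partial_BF<0$ on $[A_0,\infty)\times\{B\}$.\\
(iv). For all small $B$ we have $\partial_AF>0$ on $I\times\{B\}$.\\
(v). $\liminf_{A\to\infty,\,B\to0}F(A,B)\ge3$.\\
(vi). For all large $A$ we have $\partial_BF\ne0$ at the points of $\{A\}\times I$ where $F\le U$.
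\end{lemma}

\begin{proof}
Let $w_P$ be the anticonformal map of $P$ onto the sector $\{|w|\le1,\ \frac{\pi\alpha}2\le\arg w\le\pi\alpha\}$ which sends $L$ and $S_1$ to the radii in $V_L$ and $V_1$. Then $2m\En(w_P)=1$. Let $\chi_\delta$ be the cutoff which is $0$ within distance $\delta^2$ of $o$, is $1$ beyond distance $\delta$, and is linear in the logarithm of the distance in between. Then $\En(\chi_\delta)\to0$ as $\delta\to0$, uniformly in $(A,B)$.

(i). Take $\chi=\frac\pi2\chi_{\sqrt A}$. The map $(w_P\cos\chi,\sin\chi)$ is a competitor, and its gradient is bounded by $|\nabla w_P|+|\nabla\chi|$.

(ii). Let $R=\av{|w|^2}^{1/2}$ and $Z=\av{z^2}^{1/2}$. By \ref{E:modes}, $\En(u)\ge I_1+I_2+I_3$, where
\begin{align*}
I_1&=\textstyle\int_{-B}^0(R'^2+\alpha^2R^2)\ge\alpha\tanh(\tfrac32)R(0)^2\ge\tfrac34\alpha R(0)^2,\\
I_2&=\textstyle\int_0^A(R'^2+\tfrac14\alpha^2R^2)\ge\tfrac\alpha2\big(R(A)^2-R(0)^2\big),\\
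I_3&=\textstyle\int_{-B}^AZ'^2+\tfrac14\int_0^AZ^2\ge\tfrac12\tanh(\tfrac A2)Z(A)^2\ge\tfrac34\alpha Z(A)^2 .
\end{align*}
Hence $F\ge1+\frac{2m}3(I_1+I_3)$. Since $R(-B)^2+Z(-B)^2=1$, the sum $I_1+I_3$ has a positive lower bound independent of $A$.

(iii). Testing $q\ge0$ with $\max(-t,0)\in\Hc^z$ gives $\av{\rho}_{-B}\le1/B$. The coefficient $c=\av{\Re(we^{-i\alpha\theta})}$ therefore satisfies
\[
\alpha\,\frac{c(-B)\cosh b-c(0)}{\sinh b}=-c'(-B)\le\frac1B,\qquad\text{so}\qquad c(-B)\le\frac1b+\frac1{\cosh b}.
\]
We have $\Re(we^{-i\alpha\theta})\ge|w|/2$, and $z\ge1-|w|$ on $T$. So $z_0(-B)\to1$ as $B\to\infty$, uniformly in $A$. On the other hand $z\le1$ and $z=0$ on $L$. The maximum principle on $[-1,A_0]\times[0,\pi]$ bounds $z_0(0)$ by a constant less than $1$ which depends only on $A_0$. Now apply \ref{L:flux}.

(iv). Let $A_j\to A\in I$ and $B_j\to0$, with minimizers $u_j$. Let $v_j=(R_j(t)e^{i\alpha\theta/2},0)$ be harmonic with $R_j(-B_j)=R_j(A_j)=1$. Put $\chi=\chi_\delta$, so that $\chi v_j\in\Hc$ for large $j$. Testing the equation of $u_j$ with $\chi^2u_j$, and then using \ref{P:min}.iii, we get
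\[
\|\chi\nabla u_j\|_2^2-2\|\chi\nabla u_j\|_2\|\nabla\chi\|_2\le\int_{T\cup E}\rho_j\chi^2\le\|\nabla(\chi v_j)\|_2^2 .
\]
Thus $\|\chi\nabla u_j\|_2\le\|\nabla v_j\|_2+3\|\nabla\chi\|_2$. Let $j\to\infty$ along a subsequence and then $\delta\to0$. We obtain a limit $u$ on $[0,A]\times[0,\pi]$ with $|u|=1$ at both ends and $2m\En(u)\le2\tanh\frac{\alpha A}4$. This is the equality case of \ref{E:cyl}. The convergence is smooth near $t=A/2$, so \ref{E:dF} gives $\partial_AF(A_j,B_j)\to\frac\alpha2\cosh^{-2}\frac{\alpha A}4>0$.

(v). We may assume that $F$ stays bounded. The maps $u'=\chi_\delta u$ and $u''=(1-\chi_{\delta^2})u$ are nonzero on disjoint sets. So $\En(u')+\En(u'')\le\En(u)+o(1)$ as $\delta\to0$. By \ref{E:cyl}, $\liminf_{A\to\infty}2m\En(u')\ge2-\delta/\pi$.

The map $u''\circ w_P^{-1}$ extends equivariantly to the unit disk and has mean zero on the unit circle. Its Dirichlet integral is therefore at least the integral of its squared norm over the circle. Hence $2m\En(u'')$ is at least the proportion of the arc of the sector covered by $w_P(T')$, where $T'$ is the part of $T$ within distance $\delta^4$ of $o$. As $B\to0$, the extremal distance from $S_1$ to $(T\setminus T')\cup S_0\cup E$ tends to infinity, uniformly for $A\ge1$. By conformal invariance the image of the latter arc shrinks to a point, so the proportion tends to $1$. Finally let $\delta\to0$.

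(vi). Suppose that $F\le U$ and $\partial_BF=0$ at points $(A_j,B_j)$ with $A_j\to\infty$ and $B_j\to B\in I$. A subsequence of the minimizers has a weak limit $u$ on $[-B,\infty)\times[0,\pi]$, which is harmonic with $|u|=1$ on $T$. Applying \ref{E:cyl} on $A_j/2<t<A_j$ gives $2m\En(u)\le U-1<2$.

The Hopf functions are bounded in $L^1$ and extend by reflection, so they converge locally uniformly away from $o$. The limit $\Omega$ is monotone along $T\cup S_0$, has a zero on $T$, and tends to $0$ as $t\to\infty$. Hence $\Omega\equiv0$.

Compactify the infinite cylinder of the limit surface by a point. Then $u$ is a conformal harmonic map into $\B^3$ of area less than $2\pi$. By equivariance it vanishes at $o$ and at the added point. But the monotonicity formula bounds the area below by $\pi$ times the number of zeros, a contradiction. (The formula follows by testing the equation with $(\max(|u|,\epsilon)^{-2}-1)u$, and needs only that the trace of $u$ has norm one.)
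\end{proof}

\section{An upper bound along a separating curve}\label{S:up}

Let $d=\alpha\log4$. Define $s_*>1$, $a$, $A_1$ and $U_m$ by
\begin{equation}\label{E:U}
s_*-\operatorname{arccoth}s_*=d,\qquad e^{-2a}=\frac{s_*^2-1}{s_*^4},\qquad A_1=2ma,\qquad U_m=1+\frac2{s_*}+0.021\,\alpha .
\end{equation}
The number $s_*$ increases with $d$, equals $s_\infty$ at $d=0$, and lies in $(1.379,1.38)$ when $m=3$. Hence
\begin{equation}\label{E:a}
0.21<e^{-2a}<\tfrac14,\qquad a+d<1.2 .
\end{equation}
(For the last inequality, $a<0.7$ if $m=3$, while $a<0.79$ and $d<0.35$ if $m\ge4$.) The derivative of $2/s_*$ with respect to $d$ is $-2(s_*^2-1)/s_*^4<-0.42$. Therefore
\begin{equation}\label{E:Ubound}
U_3<2.46,\qquad U_m<1+\frac2{s_\infty}-\frac\alpha2<2.67\quad\text{for all }m\ge3 .
\end{equation}

\begin{prop}\label{P:up}
There is $B_1\in(0,3m/2)$ such that $F^0(A_1,B_1)\le U_m$, and $F(A_1,B)\le U_m$ for all $B\ge B_1$.
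\end{prop}

\begin{proof}
Let $A=A_1$ and $B=mb$ with $b\ge a$. Then $2B\ge A\ge\log64$. Put $Y=e^{t+i\theta}$ and $s=b+d$.

By \emph{truncating} a decaying mode $ce^{-\mu|t|}$ at distance $l$ we mean replacing it by $c\sinh(\mu(l-|t|))/\sinh(\mu l)$. This changes its energy from $\mu c^2$ to $(\mu+\omega(\mu,l))c^2$, where $\omega(\mu,l)=2\mu/(e^{2\mu l}-1)$ decreases in both variables.

\textit{Step 1: the horizontal component.}
With $c_j=\binom{\alpha/2}{j}$, the complex conjugate of $(1+Y)^{\alpha/2}Y^{-\alpha}$ equals
\[
\sum_{j\ge0}c_je^{(j-\alpha)t}e^{i(\alpha-j)\theta}\quad(t\le0),\qquad\qquad \sum_{j\ge0}c_je^{-(j+\alpha/2)t}e^{i(j+\alpha/2)\theta}\quad(t\ge0).
\]
We have $|c_j|\le\alpha/(2j)$ for $j\ge1$, and $j^2c_j^2-(j+1)^2c_{j+1}^2=\frac\alpha2(2j-\frac\alpha2)c_j^2$. So the terms with $j\ge1$ have total energy $\sum_{j\ge1}(2j-\frac\alpha2)c_j^2=\frac\alpha2$.

Let $\kappa>0$ and $p\in(0,1]$. Multiply both series by $\kappa$ and truncate the terms with $j\ge1$ at $t=-B$ and $t=A$. Replace the two coefficients with $j=0$ by the harmonic ones with values $p,\kappa,1$ at $t=-B,0,A$. This defines $w\in\Hc^w$ with $|w|=p$ on $T$, $|w|=1$ on $E$, and
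\[
2m\En(w)=\kappa^2+\Big[(1+\kappa^2)\coth a-\frac{2\kappa}{\sinh a}\Big]+2\Big[(p^2+\kappa^2)\coth b-\frac{2p\kappa}{\sinh b}\Big]+\kappa^2\epsilon,
\]
where
\[
\epsilon\le\tfrac\alpha2\Big(\omega(\tfrac23,\log8)+(\tfrac{\pi^2}6-1)\,\omega(\tfrac53,\log8)+\tfrac{\pi^2}6\,\omega(1,\log64)\Big)<0.046\,\alpha .
\]
Choose $\kappa=\big(\frac1{\sinh a}+\frac{2p}{\sinh b}\big)/(1+\coth a+2\coth b)$. Then $\kappa\le\frac23$, because $(3-2\cosh x)/\sinh x\le\frac23$ for $x\ge\log2$. With $\delta=\frac12e^{-2a}$, $\lambda=e^{-a-b}$ and $D=1-\delta-\frac12\lambda^2$, substitution gives
\begin{equation}\label{E:wtest}
2m\En(w)\le-1+2p^2+2(1-p\lambda)^2/D+0.021\,\alpha .
\end{equation}

\textit{Step 2: the vertical component.}
The harmonic function $Z=2\log\big|(1+\sqrt{1+Y})/\sqrt Y\big|$ vanishes for $\theta=\pi$, $t\ge0$. It has zero normal derivative on the rest of the boundary of the infinite strip. For $t\le0$,
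\[
Z=\log4-t+\sum_{j\ge1}d_je^{jt}\cos j\theta,\qquad |d_j|=\frac{1}{j4^j}\binom{2j}{j}\le\frac1{2j}.
\]
For $t\ge0$ its first mode is $2e^{-t/2}\cos\frac\theta2$, so its energy on $t>A$ is at least $e^{-A}$. By Green's formula, the energy on $t>0$ and the energy of the high modes on $t<0$ add up to $\log4$.

Truncate the high modes at $t=-B$ and restrict to $P$. The truncation costs at most $\frac{\pi^2}{48}\omega(1,B)\le e^{-2B}\le e^{-A}$, and the restriction saves at least as much. So the result has energy at most $B+\log4=ms$, and it equals $ms$ on $T$. A multiple $z$ of it satisfies $z=\sqrt{1-p^2}$ on $T$ and
\begin{equation}\label{E:ztest}
2m\En(z)\le2(1-p^2)/s .
\end{equation}
We have $|(w,z)|\ge1$ on $T\cup E$. The nearest point projection onto $\B^3$ turns $(w,z)$ into a competitor without increasing the energy.

\textit{Step 3: the choice of $p$.}
By \ref{E:a}, $0.84<D<0.9$, and $(1-\frac1s)D-\lambda(1-\lambda)$ is negative at $b=a$ and positive for $b\ge\frac32$. Let $b_1\in(a,\frac32)$ be its largest zero and $B_1=mb_1$. For $b\ge b_1$ we have $s>1$, and
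\[
p:=\lambda/\big((1-\tfrac1s)D+\lambda^2\big)\in(0,1].
\]
At $b=b_1$ we have $p=1$, and hence $z\equiv0$. With this $p$, the right sides of \ref{E:wtest} and \ref{E:ztest} add up to $f(s)+0.021\alpha$, where
\[
f(s)=-1+\frac2s+\frac2{1-\delta+\delta\,\xi(s)},\qquad \xi(s)=e^{2d-2s}\,\frac{s+1}{s-1}.
\]

\textit{Step 4: $f\le1+2/s_*$ on $(1,\infty)$.}
By \ref{E:U} we have $\xi(s_*)=1$, $f(s_*)=1+2/s_*$ and $f'(s_*)=0$. Put $k=1+1/s_*$ and $1/s_1=k-1/(1-\delta)$, so that $0<s_1<2$. The claim is equivalent to
\[
\delta\,\xi(s)\ge(1-\delta)\,\frac{1-s/s_1}{ks-1}.
\]
This is trivial for $s\ge s_1$. On $(1,s_1)$ the logarithm of the ratio of the two sides has second derivative
\[
\Big(\frac1{(s-1)^2}-\frac1{(s-1/k)^2}\Big)+\Big(\frac1{(s_1-s)^2}-\frac1{(s+1)^2}\Big)>0 .
\]
It vanishes at $s_*$ together with its first derivative, so it is nonnegative.
\end{proof}

\begin{lemma}\label{L:curve}
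There is a properly embedded line $\Gamma\subset\Qc$ on which $F\le U_m$, and which separates $p_*:=(\log3,\,3m/2)$ from $\{A>A_1\}$.
\end{lemma}

\begin{proof}
By \ref{P:crit}.i the continuous vector field $-\big((\partial_AF^0)_+,(\partial_BF^0)_+\big)$ has no zeros. Along a maximal forward integral curve from $(A_1,B_1)$, both coordinates are nonincreasing and $F^0$ decreases strictly. The curve therefore tends to $\partial\Qc$, and $F\le F^0\le U_m$ on it. Let $\Gamma$ be its union with $\{A_1\}\times[B_1,\infty)$. Since $\log3<A_1$ and $B_1<3m/2$, the horizontal ray to the right of $p_*$ crosses $\Gamma$ exactly once.
\end{proof}

\section{A lower bound at one point}\label{S:low}

We estimate $F(p_*)$ by solving a linear Steklov problem explicitly. The solution involves one quotient of periods, which we bound first. For $0<r\le1$ let
\begin{equation}\label{E:n}
n(r)=\frac{J(\alpha+1)}{J(\alpha)},\qquad J(k)=\int_0^1s^{\frac\alpha2-1}(1-s)^{-\frac\alpha2}\big(1+(r^{-2}-1)s\big)^{-k}\,ds .
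\end{equation}

\begin{lemma}\label{L:n}
$n(1/3)\ge0.758$ if $m=3$, and $n(1/3)\ge0.799$ if $m\ge4$.
\end{lemma}

\begin{proof}
Put $x=1-r^2$. By Euler's integral and Pfaff's transformation, $n=N/D$, where $N={}_2F_1(-\alpha,\frac\alpha2;1;x)$ and $D={}_2F_1(1-\alpha,\frac\alpha2;1;x)$. The contiguous relations read
\[
xN'=\alpha(N-D),\qquad x(1-x)D'=\alpha N-\alpha(1-\tfrac x2)D .
\]
So $\xi=2-1/n$, as a function of $v=-2\log r$, satisfies
\[
\xi'=-\frac\alpha2\,\xi-\alpha\,\frac{(1-\xi)^2}{e^v-1},\qquad \xi(0)=1,\qquad\xi'(0)=-\frac\alpha2 .
\]
Let $\gamma=0.525\,\alpha\le0.175$. We claim that $\xi>e^{-\gamma v}$ for $0<v\le\log9$. At a first point of equality we would have $\xi'\le-\gamma\xi$, that is
\[
0.025\le\frac{4\sinh^2(\gamma v/2)}{e^v-1}\le\frac{1.02\,\gamma^2v^2}{1.3\,v^2}<0.0241,
\]
which is false. Hence $n(1/3)\ge1/(2-3^{-1.05\alpha})$, and the lemma follows.
\end{proof}

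\begin{prop}\label{P:low}
$F(p_*)>2.46$ if $m=3$, and $F(p_*)>2.67$ if $m\ge4$. In particular $F(p_*)>U_m$.
\end{prop}

\begin{proof}
Let $r=1/3$, $A=\log3$, $B=3m/2$ and $n=n(r)$. On the half-strip $t\le A$ we use the coordinates
\[
y=re^{t-i\theta},\qquad x=\frac{y+r}{1+ry},
\]
which both range over the lower half of the unit disk. The side $E$ lies on the unit circle, $o$ is $x=0$, and $t=-\infty$ is $y=0$, $x=r$. We write $\av{\cdot}_x$ and $\av{\cdot}_y$ for the means over $E$ with respect to the arc lengths of $x$ and $y$. Choose
\[
(\sigma,\tau)=(0.89,\,0.346)\ \text{ if }m=3,\qquad(\sigma,\tau)=(0.92,\,0.42)\ \text{ if }m\ge4,
\]
and let $Q(v)=\En(v)-\alpha\sigma\av{|v|^2}_x-\alpha\tau\av{|v|^2}_{-B}$. For the minimizer $u$,
\begin{equation}\label{E:FQ}
F(p_*)=2(\sigma+\tau)+2m\,Q(u).
\end{equation}

\textit{Step 1: the high modes.}
Let $k_\mu=e^{-2\mu B}\frac{\mu+\alpha\tau}{\mu-\alpha\tau}$. The positive solution $e^{\mu t}+k_\mu e^{-\mu t}$ of $c''=\mu^2c$ satisfies the Robin condition
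\begin{equation}\label{E:robin}
-c'(-B)=\alpha\tau\,c(-B).
\end{equation}
Hence every high coefficient of $u$ satisfies
\[
\int_{-B}^0(c'^2+\mu^2c^2)-\alpha\tau c(-B)^2\ge\mu\,\frac{1-k_\mu}{1+k_\mu}\,c(0)^2\ge(\mu-2\mu k_\mu)\,c(0)^2 .
\]
Let $\tilde u$ be obtained from $u$ by replacing each high coefficient by $c(0)e^{\mu t}$ on $(-\infty,0]$. Let $\tilde Q$ be the modification of $Q$ in which the high modes contribute their energy on $(-\infty,0]$ and no boundary term at $t=-B$. The low modes are treated as in $Q$. Then
\[
2mQ(u)\ge2m\tilde Q(\tilde u)-\epsilon,\qquad \epsilon=4m\sum\mu k_\mu\,c(0)^2 .
\]
Here $\sum c(0)^2\le1$ and $\mu k_\mu$ decreases in $\mu$. So for $m\ge4$,
\[
\epsilon\le4(m-1)e^{-3(m-1)}\tfrac{m-1+\tau}{m-1-\tau}<0.002 .
\]
For $m=3$ the coefficient of frequency $\frac23$ is $\av{|w|\cos(\arg w+\frac23\theta)}_0$. Its absolute value is at most $\frac3{2\pi}$, because $0\le\arg w\le\frac\pi3$. Therefore $\epsilon\le8k_{2/3}(\frac3{2\pi})^2+12k_1<0.009$.

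Since $2(\sigma+\tau)$ equals $2.472$ and $2.68$ in the two cases, it suffices by \ref{E:FQ} to prove $\tilde Q(\tilde u)\ge0$. We treat the two components separately, as follows. We first check that $\tilde Q\ge0$ on maps which vanish on $E$. We then construct a harmonic map $v$ on the half-strip with the values of $u$ on $E$ and the reflection symmetries of $\Hc$, whose high modes decay and whose low mode satisfies \ref{E:robin}. Such a $v$ minimizes $\tilde Q$ for its values on $E$, and
\[
\tilde Q(v)=\av{v\cdot v_t}_y-\alpha\sigma\av{|v|^2}_x .
\]

\textit{Step 2: the vertical component.}
The Green function
\[
G=\log\left|\frac{(1-\sqrt r\sqrt x)(\sqrt x+\sqrt r)}{(1+\sqrt r\sqrt x)(\sqrt x-\sqrt r)}\right|
\]
vanishes on $L\cup E$, and its low mode is $\log\frac94-t$. Put $l=B+\log\frac94$. If $\zeta$ vanishes on $L\cup E$, its pairing with $G$ in the energy part of $\tilde Q$ is $\av{\zeta}_{-B}$. In particular $G$ has energy $l$. Since $\alpha\tau l<1$, the Cauchy--Schwarz inequality gives $\tilde Q(\zeta)\ge0$.

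On $E$ write $z=\Re(\sqrt xH(x))$, where $H=\sum_{j\ge0}H_jx^j$ has real coefficients. The required solution is
\[
v=\Re(\sqrt xH)+cG,\qquad c=\frac{\sqrt rH(r)}{m/\tau-l}.
\]
Green's formula gives $\av{zG_t}_y=-\sqrt rH(r)$, and so
\[
\tilde Q(v)=\frac12\sum_{j\ge0}\big(j+\tfrac12-\alpha\sigma\big)H_j^2-\frac{rH(r)^2}{m/\tau-l}.
\]
By Cauchy--Schwarz this is nonnegative provided that
\[
\frac1\tau\ge\frac32+\alpha\Big(\log\frac94+\frac23\sum_{j\ge0}\frac{9^{-j}}{j+\frac12-\alpha\sigma}\Big).
\]
For $m=3$ the sum is less than $5.017$, the right side is less than $2.886$, and $1/\tau>2.89$. For $m\ge4$ the sum is less than $3.8$, the right side is less than $2.34$, and $1/\tau>2.38$.

\textit{Step 3: a Green function for the horizontal component.}
Let $\Phi=x^{\alpha/2}y^{-\alpha}$ on the lower half-plane, with arguments in $[-\pi,0]$. Then $|\Phi|=1$ on $E$. On the real $y$-axis, $\arg\Phi$ equals $0$ on $(0,\infty)$, $\frac{\pi\alpha}2$ on $(-\frac1r,-r)$, and $\pi\alpha$ on the two remaining intervals. Let $f$ be a primitive of
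\[
\alpha\,\Phi\,\Big(\frac{1-n}{y+r}-\frac1y\Big)\,dy,\qquad\text{and set}\qquad\Psi(y)=f(y)-f(1/\bar y).
\]
Under the substitution $y=-r-(\frac1r-r)s$, the definition \ref{E:n} of $n$ says exactly that $f(-r)=f(-\frac1r)$. It follows that $\Psi$ maps $S_0,S_1,L$ into $V_0,V_1,V_L$, with normal derivative orthogonal to these subspaces. It is harmonic and has finite energy near $o$. On $E$,
\begin{equation}\label{E:Psi}
\Psi=0,\qquad\Psi_t=2yf'(y)=-2\alpha\Phi\Big(1-\frac{1-n}{1+r\bar y}\Big).
\end{equation}
Expanding $f$ at $y=0$ and at $y=\infty$ shows that the high modes of $\Psi$ decay and that its low mode is $r^{\alpha/2}y^{-\alpha}-nr^{-\alpha/2}\bar y^{\alpha}$. There is no constant term, since it would lie in $\R\cap e^{i\pi\alpha}\R$.

\textit{Step 4: the horizontal component.}
Since $\tau<\tanh\frac32$, the low mode contributes nonnegatively to $\tilde Q$. So $\tilde Q\ge0$ on horizontal maps which vanish on $E$.

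On $E$ write $w=\Phi(\varphi+\bar\psi)$, where $\varphi,\psi$ are power series in $x$ with real coefficients and $\psi(0)=0$. Let $\varphi_r,\psi_r$ be their values at $x=r$, and $\varphi_0=\varphi(0)$. We take
\[
v=\Phi\varphi+\overline{\psi/\Phi}-c\Psi,\quad\text{with low mode}\quad(\varphi_r-c)\,r^{\alpha/2}y^{-\alpha}+(\psi_r+cn)\,r^{-\alpha/2}\bar y^\alpha .
\]
Condition \ref{E:robin} holds when
\[
c=\frac{\varphi_r-\vartheta\psi_r}{1+n\vartheta},\qquad\text{where}\quad\vartheta=r^\alpha e^{-3}\,\frac{1+\tau}{1-\tau}.
\]
Let $\Dc(\varphi)=\frac1\pi\int_{|x|<1}|\varphi'|^2$, which is invariant under the change from $x$ to $y$. On $E$ we have $y\Phi_y/\Phi=\frac\alpha2|\frac{dx}{dy}|-\alpha$. By Cauchy's formula, the means of $\bar\varphi/(1+r\bar y)$ and $\psi/(1+r\bar y)$ over the circle $|y|=1$ are $\varphi_r$ and $\psi(0)=0$. Together with \ref{E:Psi} this gives
\begin{multline*}
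m\tilde Q(v)=m\Dc(\varphi)-(\sigma-\tfrac12)\av{|\varphi|^2}_x-\av{|\varphi|^2}_y\\
+m\Dc(\psi)-(\sigma+\tfrac12)\av{|\psi|^2}_x+\av{|\psi|^2}_y+2c\,(n\varphi_r+\psi_r).
\end{multline*}
Expanding in powers of $x$ or of $y$, we have
\begin{gather*}
\av{|\varphi|^2}_x\le\varphi_0^2+\Dc(\varphi),\qquad\av{|\varphi|^2}_y\le\varphi_r^2+\Dc(\varphi),\qquad(\varphi_r-\varphi_0)^2\le\Dc(\varphi)\log\tfrac98,\\
\av{|\psi|^2}_x\le\Dc(\psi),\qquad\av{|\psi|^2}_y=\av{|\psi/x|^2}_y\ge9\psi_r^2,\qquad\psi_r^2\le\Dc(\psi)\log\tfrac98 .
\end{gather*}
So with $K=(m-\frac12-\sigma)/\log\frac98$,
\[
m\tilde Q(v)\ge K(\varphi_r-\varphi_0)^2-(\sigma-\tfrac12)\varphi_0^2-\varphi_r^2+(K+9)\psi_r^2+\frac{2(\varphi_r-\vartheta\psi_r)(n\varphi_r+\psi_r)}{1+n\vartheta}.
\]
The derivatives of the last term in $n$ and in $\vartheta$ are $2c^2$ and $-2(n\varphi_r+\psi_r)^2/(1+n\vartheta)^2$. We may therefore replace $n$ and $K$ by lower bounds, and $\vartheta$ by an upper bound. Minimizing over $\varphi_0$ and $\psi_r$, we see that the form is nonnegative if
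\begin{equation}\label{E:wcond}
\frac{2n}{1+n\vartheta}\ge1+\frac{(\sigma-\frac12)K}{K-\sigma+\frac12}+\Big(\frac{1-n\vartheta}{1+n\vartheta}\Big)^2\frac1{K+9-2\vartheta}.
\end{equation}
Using \ref{L:n} we obtain the following bounds.
\[
\begin{array}{c|ccc|cc}
&n\ge&K\ge&\vartheta\le&\text{left side of \ref{E:wcond}}&\text{right side of \ref{E:wcond}}\\ \hline
m=3&0.758&13.6&0.0711&>1.4384&<1.4375\\
m\ge4&0.799&21.9&0.122&>1.456&<1.451
\end{array}
\]
This proves the two lower bounds. The last assertion follows from \ref{E:Ubound}.
\end{proof}

\section{The mountain pass argument and the main theorem}\label{S:main}

\subsection*{The critical points}

\begin{prop}\label{P:two}
For each $m\ge3$, $F$ has a critical point where $F\le U_m$ and a critical point where $F>U_m$.
\end{prop}

\begin{proof}
\textit{Step 1: a compact rectangle.}
Let $c_0>1$ be the infimum in \ref{L:ends}.ii, and recall that $U_m<3$. We choose $\Rc=[A_-,A_+]\times[B_-,B_+]$ in the following order, using parts i, iii, v, vi and iv of \ref{L:ends}.
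\begin{itemize}
\item $A_-<\log3$ is such that $F<c_0$ on $\{A=A_-\}$.
\item $B_+>3m/2$ is such that $\partial_BF<0$ on $[A_-,\infty)\times\{B_+\}$.
\item $A_2>A_1$ and $B_2<B_1$ are such that $F>U_m$ on $[A_2,\infty)\times(0,B_2]$.
\item $A_+\ge A_2$ is such that $\partial_BF\ne0$ at the points of $\{A_+\}\times[B_2,B_+]$ where $F\le U_m$.
\item $B_-\le B_2$ is such that $\partial_AF>0$ on $[A_-,A_+]\times\{B_-\}$.
\end{itemize}

\textit{Step 2: the mountain pass.}
Let $c$ be the supremum of $\min_\gamma F$ over all paths $\gamma$ in $\Rc$ from $p_*$ to the right edge. The horizontal path shows that $c\ge c_0$. Every path meets $\Gamma$, so $c\le U_m<F(p_*)$ by \ref{L:curve} and \ref{P:low}. The compact set $X=\Rc\cap\{F=c\}$ thus avoids $p_*$, the left edge, and the lower right corner.

Suppose that $X$ contains no critical point. Near each point of $X$ choose a constant vector field which increases $F$. We take $-\partial_B$ on the top edge, $\partial_A$ on the bottom edge, and $\pm\partial_B$ on the right edge. A partition of unity gives a smooth field $V$, supported near $X$, with $dF(V)\ge0$ on $\Rc$ and $dF(V)>0$ on $X$. Its forward flow fixes $p_*$ and preserves both $\Rc$ and the right edge. For small $\epsilon>0$ the time-one map sends $\Rc\cap\{F\ge c-\epsilon\}$ into $\{F\ge c+\epsilon\}$. This contradicts the definition of $c$.

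\textit{Step 3: the maximum.}
Let $\Qc_*$ be the component of $\Qc\setminus\Gamma$ which contains $p_*$. The maximum of $F$ on $\overline{\Qc_*}\cap\Rc$ exceeds $U_m$, so it is not attained on $\Gamma$. By Step 1 it is not attained on the left, top or bottom edge, and $\overline{\Qc_*}$ does not meet the right edge. It is therefore attained at a critical point.
\end{proof}

\subsection*{The main theorem}

We need the following classification from \cite[Section 3]{KL}. Consider the catenoidal annuli about the $z$-axis in the upper half-ball which have one boundary circle in $\D$ and meet $\Sph^2$ orthogonally along the other. They form a smooth family $\K^+_\beta$, $\beta\in[\beta_{min},\pi/2)$, where $\tan\beta$ is the derivative of the radius with respect to $z$ at $z=0$. The radius $r_\beta$ at $z=0$ is strictly decreasing in $\beta$, and $\K_0^+=\K\cap\{z\ge0\}$. The first variation formula gives $\frac d{d\beta}\area(\K_\beta^+)=-2\pi r_\beta\frac{dr_\beta}{d\beta}\sin\beta$. Hence
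\begin{equation}\label{E:Kbeta}
\area(\K_\beta^+)\ge\tfrac12\area(\K),\quad\text{with equality only for }\beta=0 .
\end{equation}
An area comparison of this kind is used for Ketover's surfaces in \cite[Appendix D]{CSW}.

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\Sigma_g$ and $\Sigma'_g$ be the surfaces which \ref{P:emb} associates to the two critical points in \ref{P:two}. They satisfy (i) and (ii), and (iii) follows from \ref{E:Ubound}. To prove (iv), let $u$ be the minimizer which parametrizes $\Sigma_g$ and let $m\to\infty$. It suffices to argue along subsequences.

\textit{Step 1: the modulus $b=\alpha B$ stays in a compact subset of $(0,\infty)$.}
The boundary length of $\Sigma_g$ is twice its area. So the lengths of $u(T)$ and $u(E)$ add up to $\frac{\pi\alpha}2F<\pi\alpha(\frac12+\frac1{s_\infty})$. The arc $u(E)\subset\Sph^2$ joins $V_L$ to $V_0$ and so has length at least $\frac{\pi\alpha}2$. Hence $u(T)$ has length less than $\pi\alpha/s_\infty$. Since $\arg w$ varies by $\pi\alpha$ along $T$, we have $\min_T|w|<1/s_\infty$. It follows that $z\ge\frac12$ on $T$ for large $m$. We also have $z=O(\alpha)$ on $E$, and $\En(u)\le\frac32\alpha$.

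Next, $z_0(0)=O(\sqrt\alpha)$. For $A\ge1$ this holds because the frequencies of $z$ on $t\ge0$ are at least $\frac12$. For $A\le1$ it follows by integrating $z_0'$ from $E$. The inequality $(z_0(-B)-z_0(0))^2\le B\En(u)\le\frac32b$ now bounds $b$ below, and \ref{L:flux} bounds it above.

\textit{Step 2: the catenoidal parts.}
The $2m$ copies of $P\cap\{t\le0\}$ under the group generated by $\Rf_0$ and $\Rf_1$ form a flat cylinder. After scaling by $\alpha$ it is $[-b,0]\times\R/2\pi\Z$. On it the maps $u$ are bounded in $H^1$, so a subsequence converges weakly, and smoothly in the interior.

The limit is harmonic, conformal and $O(2)$-equivariant. It has $z=0$ at one end, and $z\ge\frac12$ and $|u|=1$ at the other. The free boundary condition says that $\int(z\nabla w-w\nabla z)\cdot\nabla\zeta=0$ for all smooth functions $\zeta$ vanishing near $t=0$, and this identity passes to the limit. So the limit parametrizes some $\K_\beta^+$. The remaining $2m$ copies converge to its mirror image $\K_\beta^-$.

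\textit{Step 3: the limit.}
Let $\nu$ be a limit of the area measures of $\Sigma_g$. Its mass is at most $\area(\K)+\pi$. By Step 2, off $\D$ it dominates the area measure of $\K_\beta^+\cup\K^-_\beta$. The diameters in (ii) become dense in $\D$. By the monotonicity formula $\nu$ therefore has density at least one at interior points of $\D$, and so it dominates the area measure of $\D$.

Comparing with \ref{E:Kbeta}, we find that $\beta=0$ and that $\nu$ is the area measure of $\K\cup\D$. The interior and boundary monotonicity formulas give Hausdorff convergence. Away from $\K\cap\D$ the limit is a smooth free boundary surface of multiplicity one. There the convergence is smooth by the regularity theorems of Allard \cite{All} and Gr\"uter--Jost \cite{GJ}.
\end{proof}

\end{document}
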